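\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
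\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ht}{ht}

\begin{document}
\title{Tate-linearity on mixed and exceptional Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Chai's Tate-linear conjecture for every mixed Shimura variety whose ordinary locus carries a Serre--Tate theory. This covers the Siegel modular varieties and the moduli spaces of $1$-motives at every prime, and the exceptional Shimura varieties at almost all places of degree one of the reflex field. More generally, we show that the Zariski closure in characteristic $p$ of any formal subtorus is special. A theorem of Jiang gives the conjecture for proper subvarieties of Siegel modular varieties with unramified $p$-adic monodromy, for $p>2$. Our proof uses an auxiliary polynomial, and needs neither a moduli interpretation nor any information about the non-ordinary locus.
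\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Near an ordinary point of its reduction modulo $p$, a Shimura variety is a formal torus. Noot \cite{N96} showed that special subvarieties are linear for this structure, and Moonen \cite{M98} proved the converse in characteristic $0$. In characteristic $p$ the converse is an algebraization problem. A linear subvariety lifts to a $p$-adic formal scheme over the ordinary locus, but this locus is not proper, so formal GAGA does not apply.

In this paper we solve the problem for Shimura varieties which need not be pure and need not be of abelian type. Put $\bF=\overline{\bF}_p$ and $W=W(\bF)$. Let $S$ be a mixed Shimura variety and let $\sS$ be a \textbf{Serre--Tate model} of $S$ (Definition~\ref{def:ST}). This is a smooth integral model with a lift of Frobenius, canonical coordinates, and special canonical lifts. The basic example is the Siegel modular scheme with its non-ordinary locus removed. For $x\in\sS(\bF)$ the completion $\sS_W^{/x}$ is a formal torus, and each formal subtorus $\sT\subseteq\sS_\bF^{/x}$ lifts uniquely to a formal subtorus $\widetilde\sT\subseteq\sS_W^{/x}$.

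\begin{defn}
Let $X\subseteq\sS_\bF$ be an irreducible locally closed subvariety.
\begin{enumerate}
\item The \textbf{reduction} of a subvariety of $S_{\Qbar}$ is the special fiber of its Zariski closure in the integral model. We call $X$ \textbf{special} if it is dense in an irreducible component of the reduction of a special subvariety.
\item We call $X$ \textbf{Tate-linear} if $X^{/x}$ is a formal subtorus for some $x\in X(\bF)$.
\end{enumerate}
\end{defn}

For Siegel modular varieties, the next two conjectures are due to Chai \cite[Conjecture 7.2]{Ch03} and to Jiang \cite{J23,J25} respectively.

\begin{conj}[Tate-linear conjecture]\label{conj:Tl}
Tate-linear subvarieties are special.
\end{conj}

\begin{conj}[Log Ax--Lindemann conjecture]\label{conj:logAL}
Let $x$ be a smooth point of $X$. The smallest formal subtorus containing $X^{/x}$ is a branch of a special subvariety.
\end{conj}

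Chai studied Conjecture~\ref{conj:Tl} on Hilbert modular varieties \cite[\S8]{Ch03}. For $p>2$, Jiang proved both conjectures on products of GSpin Shimura varieties \cite{J23}. Using integral $p$-adic Hodge theory, he then proved Conjecture~\ref{conj:Tl} for subvarieties of Siegel modular varieties which have proper closure and unramified $p$-adic monodromy \cite[Theorem 6.1]{J25}. That theorem is our starting point. In the mixed setting, Scanlon \cite{S06} treated subvarieties of the universal abelian scheme with a dense set of torsion points on canonical lifts. As in Moonen's work, those subvarieties are algebraic in characteristic $0$ by assumption.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\sS$ be a Serre--Tate model of a mixed Shimura variety $S$, let $x\in\sS(\bF)$, and let $\sT\subseteq\sS_\bF^{/x}$ be any formal subtorus. Then the Zariski closure $Z$ of the generic fiber of $\widetilde\sT$ is a special subvariety of $S$, and the Zariski closure of $\sT$ in $\sS_\bF$ is an irreducible component of the reduction of $Z$.
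\end{theorem}

Taking $\sT=X^{/x}$ and using the models recalled in \S\ref{sub:examples}, we obtain the following.

\begin{corollary}\label{cor:main}
Conjecture~\ref{conj:Tl} holds for every Serre--Tate model. In particular, it holds on the ordinary locus of
\begin{enumerate}[label=(\alph*)]
\item a Siegel modular variety, for every $p$;
\item a moduli space of $1$-motives with principally polarized abelian part, for every $p$;
\item a Shimura variety of any Dynkin type, including $E_6$ and $E_7$, at almost every place of degree one of its reflex field;
\item a finite product of these.
\end{enumerate}
\end{corollary}

Our standing conventions on the center and the level are in \S\ref{sub:MSV}. Part (a) removes properness, unramifiedness and the condition $p>2$ from \cite[Theorem 6.1]{J25}. Part (b) includes the powers of the universal abelian scheme and the Poincar\'e torsor. Part (c) relies on Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY} for the existence of the model and its Serre--Tate theory. Theorem~\ref{thm:main} itself does not depend on those papers.

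\begin{remark}
We do not prove Conjecture~\ref{conj:logAL}, which in the Siegel case is equivalent to the characteristic $p$ Mumford--Tate conjecture \cite[Theorem 3.1]{J25}. Theorem~\ref{thm:main} reduces it to a statement entirely in characteristic $p$: the smallest formal subtorus containing $X^{/x}$ has the same dimension as its Zariski closure. Remark~\ref{rmk:limit} explains where our method stops.
\end{remark}

\subsection{Witt vectors and torsion points}
Suppose that $\sT=X^{/x}$ has dimension $d$. Let $F$ be a polynomial of degree $k$ with integer coefficients in affine coordinates on $\sS$. If $F$ does not vanish on $\widetilde\sT$, its restriction is $p^jF_0$, where $F_0$ has nonzero reduction $\overline F_0$. We compare two estimates.

First, the lift of Frobenius is a branch of a Hecke correspondence, so it overconverges. A computation with Witt vectors then shows that $\overline F_0$ is a rational function on $X$ of degree $O(k+j)$. If $\widetilde\sT$ is not algebraic, the box principle therefore gives an $F$ with small coefficients and with $j$ much larger than $k$.

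Second, the points of order dividing $p^n$ on $\widetilde\sT$ are algebraic of height $O(n)$, and a positive proportion of them form a set stable under the Galois group of a fixed number field. By Liouville's inequality, $F$ vanishes on this set for $n$ as large as a constant times $j/k$. Then $\overline F_0$ vanishes at $x$ to an order exponential in $j/k$, which contradicts the first estimate.

This follows the classical pattern of a transcendence proof. See \cite{Bost} for its use in algebraization, and \cite{BDGP} for interpolation along an isogeny class. The growth conditions on Witt vectors are of the kind studied in \cite{DLZ}. The passage from an arbitrary subtorus to the Tate-linear case uses Chai's rigidity theorem together with the stabilizer of a point. That idea is due to Chai \cite{Ch03} and was also used by Hida \cite{Hida}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects background. The two estimates are proved in Sections~\ref{sec:frob} and~\ref{sec:galois}, and Section~\ref{sec:alg} deduces Theorem~\ref{thm:main}.

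\section{Preliminaries}\label{sec:prelim}
The prime $p$ is arbitrary, and $\sigma$ denotes the Frobenius on Witt vectors. We fix an isomorphism $\bC\simeq\bC_p$. Number fields are subfields of $\bC$, and $\cO_{(E)}=E\cap\cO_{\bC_p}$ for a number field $E$.

\subsection{Mixed Shimura varieties and special points}\label{sub:MSV}
Our reference is \cite{P90}. Let $(G,\cD)$ be a mixed Shimura datum, let $N$ be the unipotent radical of $G$, and let $S=\Sh_K$ be the canonical model of
\[G(\bQ)\backslash\cD\times G(\bA_f)/K.\]
We assume that the rational points of the center of $G/N$ are discrete in its finite adelic points. This holds for adjoint data, for data of Hodge type and for moduli of $1$-motives. We also assume that $K=K_pK^p$ with $K^p$ neat. The stabilizer of a point of $\cD$ embeds in $G/N$ and is compact modulo the center. Hence:
\begin{enumerate}[label=(N)]
\item\label{N} An element of $G(\bQ)$ is trivial if it fixes a point of $\cD$, lies in a conjugate of $K^p$, and generates a bounded subgroup of $G(\bQ_p)$.
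\end{enumerate}
In particular, $\Sh_{K'K^p}\to S$ is a $K_p/K'$-torsor for every open normal subgroup $K'\subseteq K_p$.

For $g\in G(\bA_f)$, let $p_1,p_2:\Sh_{K\cap gKg^{-1}}\to S$ be the finite \'etale maps sending $[h,g']$ to $[h,g']$ and $[h,g'g]$. The image of $(p_1,p_2)$ is the Hecke correspondence $\cH_g\subseteq S\times S$. A \textbf{$p$-Hecke correspondence} is a finite union of $\cH_g$ with $g\in G(\bQ_p)$. This class is closed under transposition and composition.

Let $h\in\cD$ be special, with Hodge cocharacter $\mu_h$. Let $T_h\subseteq G$ be the smallest $\bQ$-torus through which $\mu_h$ factors, and let $E(h)$ be the field of definition of $\mu_h$. Every element of $G(\bQ)$ fixing $h$ commutes with $T_h$. We use two consequences of the reciprocity law \cite[Ch.~11]{P90}. Both hold at all levels and for all $g$ at once.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Suppose that $E(h)\subseteq\bQ_p$. If $\tau$ in the Weil group of $\bQ_p$ corresponds to $a\in\bQ_p^\times$ under the suitably normalized local reciprocity map, then $\tau[h,g]=[h,\mu_h(a)g]$.
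\item\label{R2} For every compact open subgroup $K_T\subseteq T_h(\bA_f)$ there is a number field $E'$ such that each $\tau\in\Gal(\Qbar/E')$ acts by $[h,g]\mapsto[h,tg]$ for some $t\in K_T$.
\end{enumerate}

\subsection{Flat coordinates}\label{sub:flat}
Let $\mathfrak n\subseteq\Lie G_\bC$ be the eigenspace of $\mu_h$ complementary to the zeroth step of the Hodge filtration. The map $\xi\mapsto\exp(\xi)h$ is an open immersion of $\mathfrak n$ into the dual variety $\check\cD$. It identifies the formal completion of $S_\bC$ at $[h,1]$ with that of $\mathfrak n$ at $0$. We call these the \textbf{flat coordinates}.

An element $\gamma\in G(\bQ)$ fixing $h$ acts linearly in flat coordinates, and its graph lies in a Hecke correspondence. Conversely, every branch of a Hecke correspondence at $([h,1],[h,1])$ is the graph of such a $\gamma$.

\begin{lemma}\label{lm:bialg}
Let $Z\subseteq S_\bC$ be an irreducible closed subvariety through the special point $[h,1]$. If some branch of $Z$ there is linear in flat coordinates, then $Z$ is special.
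\end{lemma}
\begin{proof}
An analytic component of the preimage of $Z$ in $\cD$ is algebraic. By \cite{UY} in the pure case and \cite[\S8]{Gao} in general, such a $Z$ is weakly special. A weakly special subvariety containing a special point is special \cite[\S4]{P05}.
\end{proof}

\subsection{Heights}
On a quasi-projective variety over $\Qbar$, let $\Ht$ be the absolute logarithmic Weil height for some projective embedding. Every morphism $\alpha$ satisfies $\Ht(\alpha(y))=O(\Ht(y)+1)$, so the following statement does not depend on the embedding.

\begin{lemma}\label{lm:height}
Let $y_0\in S(\Qbar)$ be special and let $\cH$ be a $p$-Hecke correspondence. There is a constant $C$ such that $\Ht(y)\le C(n+1)$ whenever $(y_0,y)$ lies in the $n$-th iterate of $\cH$.
\end{lemma}
\begin{proof}
Suppose first that $S$ is pure. The maps $p_1,p_2$ extend to finite maps of Baily--Borel compactifications, and they pull back the canonical ample class to the same class. The corresponding height therefore changes by a bounded amount at each step.

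In general let $\varpi:S\to S_0$ be the projection to the pure quotient. It suffices to show that
\begin{equation}\label{eq:fiberheight}
\Ht(y)=O(\Ht(\varpi(y))+1)\qquad\text{for all special }y.
\end{equation}
Choose a Levi decomposition $G=N\rtimes G_0$. Let $\delta$ be the automorphism of $G$ which is trivial on $G_0$ and acts by $2$ and $4$ on the parts of $\Lie N$ of weights $-1$ and $-2$. After passing to a finite cover, we may assume that $K=K_N\rtimes K_0$ with $\delta(K_N)\subseteq K_N$. Then $S$ is a torsor under a split torus over an abelian scheme $A\to S_0$ \cite[Ch.~3]{P90}. The induced endomorphism $\delta$ of $S$ covers $[2]$ on $A$, and is compatible with the fourth power map on the torus.

Compactify $S\to A$ to a product of $\bP^1$-bundles. Let $\mathcal M$ be the line bundle of the boundary divisor, twisted by a high power of a symmetric, rigidified, relatively ample bundle on $A$. Then $\mathcal M$ is ample relative to $S_0$, the map $\delta$ extends, and $\delta^*\mathcal M\simeq\mathcal M^{4}$. Thus
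\[\Ht_{\mathcal M}(\delta y)=4\Ht_{\mathcal M}(y)+O(\Ht(\varpi(y))+1),\]
and \eqref{eq:fiberheight} holds for the preperiodic points of $\delta$; see \cite[\S3]{CS}. Every torus in $G$ is $N(\bQ)$-conjugate into $G_0$. So a special point has the form $[h_0,\nu g_0]$, with $h_0$ and $g_0$ coming from $G_0$ and $\nu\in N(\bA_f)$. The elements $\delta^m(\nu)$, $m\ge0$, stay in a compact set, so the point is preperiodic.
\end{proof}

\subsection{Serre--Tate models}

\begin{defn}\label{def:ST}
Let $E$ be a number field containing the reflex field, whose closure in $\bC_p$ is $W(\bF_q)[1/p]$ for some $q$. A \textbf{Serre--Tate model} of $S$ is a smooth $\cO_{(E)}$-scheme $\sS$ whose generic fiber is open in $S_E$, together with a lift $\phi$ of the absolute Frobenius to its $p$-adic completion. Extending $\phi$ semilinearly to $W$, we require the following for every $y\in\sS(\bF)$.
\begin{enumerate}[label=(ST\arabic*)]
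\item\label{ST1} The complete local ring of $\sS_W$ at $y$ has the form $W[[u_1-1,\dots,u_D-1]]$ with $\phi(u_i)=u_i^p$.
\item\label{ST2} The point $\tilde y\in\sS(W)$ given by $u_i=1$ is a special point $[h,g]$ with $E(h)\subseteq\bQ_p$.
\end{enumerate}
\end{defn}

The coordinates $u_i$ make $\sS_W^{/y}$ a formal torus. This structure depends only on $\phi$, because its characters $\prod u_i^{a_i}$, $a_i\in\bZ_p$, are exactly the principal units $u$ with $\phi(u)=u^p$. Indeed, such a $u$ takes the value $1$ at $\tilde y$. Expand $\log u$ as a series in the $\log u_i$. The equation $\phi(\log u)=p\log u$ forces the series to be linear with coefficients in $\bQ_p$, and these coefficients are integral because $u$ is.

\subsection{Examples}\label{sub:examples}
Products of Serre--Tate models are again Serre--Tate models. In each example below, the non-ordinary locus is removed from the special fiber.

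\subsubsection{Siegel modular varieties}
Here $\phi$ divides an abelian scheme by the multiplicative part of its $p$-torsion. Property \ref{ST1} is in \cite[Theorem 2.1, \S4.1]{K81}. Property \ref{ST2} says that the canonical lift has complex multiplication, with the CM type given by the slope decomposition.

\subsubsection{Moduli of $1$-motives}
Consider $1$-motives $M=[\bZ^a\to J]$, where $J$ is an extension by $\bG_m^b$ of a principally polarized abelian scheme with prime-to-$p$ level structure. Their moduli space is a $\bG_m^{ab}$-torsor over a power of the universal abelian scheme. Its generic fiber is a mixed Shimura variety; see \cite{Bry} and \cite[Ch.~10]{P90}.

Let $\phi$ divide $J$ by the multiplicative part of $J[p]$. Deforming $M$ is equivalent to deforming its $p$-divisible group \cite{BM}, which is ordinary. So the deformation space is a formal torus of extension classes, with the usual symmetry condition on the abelian block. The map $\phi$ pushes an extension out along $[p]$, which gives \ref{ST1}.

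At the origin, the Frobenius endomorphism of $M$ lifts. Its characteristic polynomials on the three weight pieces are coprime. The lift is therefore isogenous to the sum of a lattice, a torus and a canonical lift, which gives \ref{ST2}.

\subsubsection{Shimura varieties of any type}
Let $S$ be pure, with reflex field contained in $\bQ_p$, and let $p$ be large. There is a smooth integral canonical model whose ordinary locus is open and dense, and every ordinary point has a canonical lift which is special \cite[Theorems 1.3 and 1.5]{BST}.

The completion of the model is formally \'etale over the stack of $(G,\mu)$-apertures \cite{MY}. An ordinary aperture reduces canonically to the parabolic subgroup of $\mu$, and conjugation by $\mu(p)$ gives the lift $\phi$. The deformation space is a tower of torsors under formal groups, whose identity section is the canonical lift. For these facts see \cite[\S\S5.4, 7.3, 7.4]{MY} and the summary in \cite[\S2.2]{Par}.

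Since $\mu$ is minuscule and defined over $\bZ_p$, the tower has one step. It is the formal torus whose cocharacter lattice is the Lie algebra of the unipotent radical, and $\mu(p)$ acts on that lattice by $p$. This is \ref{ST1}. At the canonical lift, inertia acts through the cyclotomic character followed by a cocharacter defined over $\bQ_p$. Comparing Hodge--Tate cocharacters shows that $\mu_h$ is defined over $\bQ_p$, which completes \ref{ST2}.

\section{The lift of Frobenius}\label{sec:frob}

\begin{notation}\label{not:setup}
Fix a Serre--Tate model $\sS$ and a point $x\in\sS(\bF)$. Theorem~\ref{thm:main} is unchanged if we shrink $\sS$ around $x$, conjugate $K$, or enlarge $E$ and $q$. We therefore assume that
\begin{enumerate}
\item $\sS=\Spec R$, where $R$ and $R/p$ are domains and $R$ is generated over $\cO_{(E)}$ by $z_1,\dots,z_r$;
\item $x\in\sS(\bF_q)$ with $q=p^f$, and $\tilde x=[h,1]$.
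\end{enumerate}
Let $\widehat R$ be the $p$-adic completion of $R$. Let $\Phi$ be the $W(\bF_q)$-linear endomorphism $\phi^f$ of $\widehat R$, and extend it \emph{linearly} to $W$. Let $\Lambda$ be the cocharacter lattice of $\sS_W^{/x}$.
\end{notation}

The automorphism $s=1\otimes\sigma^f$ of the complete local ring at $x$ commutes with $\phi$, so it preserves the group of characters. On this group $\Phi$ acts as $qs^{-1}$. Thus $\Phi$ is an isogeny of $\sS_W^{/x}$, and it acts on $\Lambda$ by an element of $q\GL(\Lambda)$. We say that a formal subtorus $\sT$ is \textbf{defined over $\bF_q$} if it is stable under $s$. In that case $\Phi$ preserves $\widetilde\sT$, and the kernel of $\Phi^n$ on $\widetilde\sT$ is $\widetilde\sT[q^n]$.

\subsection{Algebraicity of the lift}

\begin{proposition}\label{prop:hecke}
There is a $p$-Hecke correspondence $\cH$ such that $(\Phi(y),y)\in\cH$ for all $y\in\sS(\cO_{\bC_p})$.
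\end{proposition}
\begin{proof}
Let $y\in\sS(\bF)$ and write $\tilde y=[h',g]$ as in \ref{ST2}. This point is fixed by inertia. By \ref{R1}, there is a $\gamma\in G(\bQ)$ fixing $h'$ such that $\gamma^{-1}\mu_{h'}(1+p)\in gKg^{-1}$. As $\gamma$ commutes with $\mu_{h'}$, it satisfies the hypotheses of \ref{N}. Hence $\gamma=1$ and $g^{-1}\mu_{h'}(1+p)g\in K_p$.

Fix a faithful representation of $G$. The weights of $\mu_{h'}$ in it do not depend on $h'$. By Lagrange interpolation, $\mu_{h'}(q)$ and its inverse are polynomials in $\mu_{h'}(1+p)$, and the polynomials do not depend on $y$. So the elements $g^{-1}\mu_{h'}(q)^{\pm1}g$ lie in a compact subset of $G(\bQ_p)$ independent of $y$.

By \ref{ST1}, the point $\Phi(\tilde y)$ is the Galois conjugate $\sigma^f(\tilde y)$. By \ref{R1}, this is $[h',\mu_{h'}(q)^{\pm1}g]$. Therefore all the pairs $(\Phi(\tilde y),\tilde y)$ lie on a single $p$-Hecke correspondence $\cH$.

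If $F\in R\otimes R$ vanishes on $\cH$, its pullback to $\widehat R$ along $(\Phi,\mathrm{id})$ vanishes at every $\tilde y$. Such an element of $\widehat R$ is zero, as one sees by dividing by a power of $p$ and reducing modulo $p$.
\end{proof}

\begin{corollary}\label{cor:flat}
The germ of $\Phi$ at $\tilde x$ is induced by some $\gamma\in G(\bQ)$ fixing $h$. The coordinates $\log u_i$ differ from the flat coordinates by a linear isomorphism $\Lambda\otimes\bC_p\simeq\mathfrak n$.
\end{corollary}
\begin{proof}
The first assertion follows from Proposition~\ref{prop:hecke} and \S\ref{sub:flat}. So $\Phi$ is linear in both coordinate systems, and all its eigenvalues have absolute value $|q|$. The part of degree $m$ of the coordinate change intertwines a map with eigenvalues of absolute value $|q|^m$ and a map with eigenvalues of absolute value $|q|$. It therefore vanishes for $m\ge2$.
\end{proof}

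\begin{corollary}\label{cor:oc}
There are an integer $c\ge1$ and polynomials $F_{ij}$ over $W(\bF_q)$ such that
\begin{equation}\label{eq:oc}
\Phi(z_i)=z_i^q+\sum_{j\ge1}p^jF_{ij}(z_1,\dots,z_r),\qquad\deg F_{ij}\le cj.
\end{equation}
\end{corollary}
\begin{proof}
Since $\cH$ is finite over $S$, the element $\Phi(z_i)$ is a root of a nonzero polynomial over $R$. Let $R^\dagger\subseteq\widehat R$ be the weak completion of $R\otimes W(\bF_q)$. By Artin approximation for weakly complete algebras (\cite{Bosch}, \cite[\S2.4]{vdP}), every root in $\widehat R$ is a $p$-adic limit of roots in $R^\dagger$. The domain $\widehat R$ contains only finitely many roots, so $\Phi(z_i)\in R^\dagger$. Hence $\Phi(z_i)-z_i^q\in R^\dagger\cap p\widehat R=pR^\dagger$, which is \eqref{eq:oc}.
\end{proof}

\subsection{Degrees of leading terms}\label{sub:leading}
Let $X\subseteq\sS_\bF$ be an irreducible closed subvariety of dimension $d\ge1$, defined over $\bF_q$. Suppose that $X^{/x}$ contains a formal subtorus $\sT$ of the same dimension $d$. Let $B$ be the coordinate ring of $\widetilde\sT$, and put $\overline B=B/p$. For $b\in\overline B$, write $\ord b$ for the order of vanishing at the origin.

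Let $M_{k,j}$ be the group of polynomials $F$ in $r$ variables, with integer coefficients and degree at most $k$, such that the image of $F(z_1,\dots,z_r)$ in $B$ lies in $p^jB$. The map $F\mapsto p^{-j}F\bmod p$ identifies $M_{k,j}/M_{k,j+1}$ with a subgroup $\cL_{k,j}$ of $\overline B$.

\begin{proposition}\label{prop:leading}
There is a constant $C$ such that, for all $k\ge1$ and $j\ge0$,
\[\log\#\cL_{k,j}\le C(k+j)^d,\qquad \ord b\le C(k+j)\quad\text{for }0\ne b\in\cL_{k,j}.\]
\end{proposition}
\begin{proof}
Embed $X$ in $\bA^r\subseteq\bP^r$ by the $z_i$. Let $Y/\bF_q$ be the normalization of its projective closure, let $L$ be the function field of $Y$, and let $\Delta$ be the pullback to $Y$ of the hyperplane at infinity.

The subtorus $\sT$ is Zariski dense in $X$ and $\overline B$ is normal. So $\sT$ maps to $Y_\bF$, with center $y$ say. The map $\widehat\cO_{Y_\bF,y}\to\overline B$ is a surjection between domains of dimension $d$, hence an isomorphism. In particular, $y$ is a smooth point. An element of $L$ which is a $p$-th power in $\Frac\overline B$ therefore has zero differential, and is a $p$-th power in $L$. Thus
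\begin{equation}\label{eq:sep}
L^{\mathrm{perf}}\cap\Frac\overline B=L.
\end{equation}
We will show that
\begin{equation}\label{eq:inclusion}
\cL_{k,j}\subseteq H^0\bigl(Y,\cO((k+cj)\Delta)\bigr).
\end{equation}
This gives both bounds. The space on the right has dimension $O((k+j)^d)$ over $\bF_q$, and the multiplicity at $y$ of an effective divisor is at most its degree in a projective embedding.

Recall that a homomorphism from a $p$-torsion free ring with a Frobenius lift to a perfect field $\kappa$ lifts uniquely to a Frobenius-equivariant homomorphism to $W(\kappa)$. We obtain
\[\theta:\widehat R\to W(L^{\mathrm{perf}}),\qquad\theta_B:B\to W\bigl((\Frac\overline B)^{\mathrm{perf}}\bigr),\]
and these are compatible by uniqueness. Let $F\in M_{k,j}$ have image $b\in\cL_{k,j}$. Applying $\theta_B$ gives
\begin{equation}\label{eq:teich}
\theta(F)\equiv[b]\,p^j\pmod{p^{j+1}}.
\end{equation}
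Hence $b\in L^{\mathrm{perf}}$, and so $b\in L$ by \eqref{eq:sep}.

It remains to bound the poles of $b$. Let $w$ be the valuation of a prime divisor of $Y$, extended to $L^{\mathrm{perf}}$. The multiplicity of this divisor in $\Delta$ is $e=\max(0,-w(z_1),\dots,-w(z_r))$. For $m\ge0$ put
\[\cF_m=\Bigl\{\sum_{j\ge0}[a_j]p^j\in W(L^{\mathrm{perf}}): w(a_j)\ge-(m+cj)e\text{ for all }j\Bigr\}.\]
By homogeneity of the Witt addition law, these are closed additive subgroups. They satisfy
\[W(\bF_q)\subseteq\cF_0,\qquad\cF_m\cF_{m'}\subseteq\cF_{m+m'},\qquad p\cF_{m+c}\subseteq\cF_m,\qquad\sigma^{-f}\cF_q\subseteq\cF_1.\]
We claim that $\theta(z_i)\in\cF_1+(p^n)$ for all $i$ and all $n\ge1$. For $n=1$ this is the definition of $e$. If it holds for $n$, then \eqref{eq:oc} gives
\[\sigma^f\theta(z_i)=\theta(z_i)^q+\sum_{j\ge1}p^jF_{ij}(\theta(z_1),\dots,\theta(z_r))\in\cF_q+(p^{n+1}),\]
and applying $\sigma^{-f}$ proves it for $n+1$.

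Thus $\theta(z_i)\in\cF_1$, and $\theta(F)\in\cF_k$. By \eqref{eq:teich} we get $w(b)\ge-(k+cj)e$, which proves \eqref{eq:inclusion}.
\end{proof}

\section{Galois orbits of torsion points}\label{sec:galois}
Keep Notation~\ref{not:setup}. Let $\sT\subseteq\sS_\bF^{/x}$ be a formal subtorus of dimension $d$ defined over $\bF_q$. Let $\bD\subseteq S_{\bC_p}^{\mathrm{an}}$ be the generic fiber of $\widetilde\sT$, an open polydisc. The map $\Phi:\bD\to\bD$ is finite \'etale, and $\Sigma_n=\Phi^{-n}(\tilde x)$ is the set of the $q^{nd}$ points killed by $q^n$. By Proposition~\ref{prop:hecke} and Lemma~\ref{lm:height}, these points are algebraic and
\begin{equation}\label{eq:ht}
\Ht(y)=O(n+1)\qquad\text{for }y\in\Sigma_n.
\end{equation}
The goal of this section is the following.

\begin{proposition}\label{prop:galois}
There are a number field $E'\supseteq E$ and a constant $\epsilon>0$ such that each $\Sigma_n$ contains a $\Gal(\Qbar/E')$-stable subset $\Sigma'_n$ with at least $\epsilon q^{nd}$ elements.
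\end{proposition}

\subsection{The monodromy of the disc}
For an open subgroup $K'\subseteq K_p$, put $\bD_{K'}=\bD\times_S\Sh_{K'K^p}$. Its fiber over $\tilde x$ consists of the points $[h,k]$ with $k\in K_p/K'$. Let $\Pi\subseteq K_p$ be the monodromy group of this tower. It is the closed subgroup such that $[h,k]$ and $[h,k']$ lie in the same connected component of $\bD_{K'}$ exactly when $k'\in\Pi kK'$. Write $T=T_h$ and $\mu=\mu_h$.

\begin{lemma}\label{lm:normalize}
Some open subgroup $\Pi_0\subseteq\Pi$ is normalized by an open subgroup of $T(\bQ_p)$.
\end{lemma}
\begin{proof}
The Weil group of $W(\bF_q)[1/p]$ acts semilinearly on each $\bD_{K'}$ and permutes its connected components. So if one of its elements acts on the fibers by $[h,k]\mapsto[h,tk]$ with $t\in K_p$, then $t$ normalizes $\Pi$. By \ref{R1}, this applies to $t=\mu(a)$ for all $a\in\bZ_p^\times$ near $1$.

By finiteness of class numbers, there is an $m\ge1$ such that $\mu(q^m)=\pi t$ in $T(\bA_f)$, where $\pi\in T(\bQ)$ fixes $h$ and $t\in T(\bA_f)\cap K$. Then $[h,\mu(q^m)k]=[h,t_pk]$ at every level $K'K^p$. By \ref{R1} again, $t_p=\pi^{-1}\mu(q^m)$ normalizes $\Pi$. Hence the algebraic stabilizer of $\Lie\Pi$ in $T_{\bQ_p}$ contains the image of $\mu$, and also contains $\pi$.

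Let $T_\pi$ be the Zariski closure of $\pi^{\bZ}$, a $\bQ$-subgroup of $T$. Every geometric character $\chi$ of $T$ satisfies $|\chi(\pi)|_p=|q|_p^{m\langle\chi,\mu\rangle}$. So a character which is trivial on $T_\pi$ is trivial on $\mu$. Thus $\mu$ factors through $T_\pi$, and $T_\pi=T$ by minimality.

It follows that $T$ stabilizes $\Lie\Pi$. Take $\Pi_0$ to be the exponential of a sufficiently small Lie lattice in $\Lie\Pi$. The stabilizer of this lattice in $T(\bQ_p)$ is open.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:galois}}
Fix $n$. Since $\bD$ is irreducible, Proposition~\ref{prop:hecke} gives a single $g\in G(\bQ_p)$ such that $(\Phi^n(y),y)\in\cH_g$ for all $y\in\bD$. Put $K'=K_p\cap gK_pg^{-1}$. The space
\[\{(y,w)\in\bD\times\Sh_{K'K^p}^{\mathrm{an}}: p_1(w)=\Phi^n(y)\}\]
is finite \'etale over $\bD$. Its closed subspace defined by $p_2(w)=y$ surjects onto $\bD$, and so contains a connected component.

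The projection $(y,w)\mapsto w$ is finite \'etale over $\bD_{K'}$, and is injective on this component. It therefore identifies the component with a connected component $\bE$ of $\bD_{K'}$. Thus $p_2:\bE\to\bD$ is finite \'etale, and $p_1=\Phi^n\circ p_2$ on $\bE$. In particular, $p_2$ maps the fiber $\bE_{\tilde x}$ of $p_1$ onto $\Sigma_n$, with fibers of equal size.

Choose $w_0=[h,k]\in\bE_{\tilde x}$ with $p_2(w_0)=\tilde x$, and put $g_n=kg$. The fiber $\bE_{\tilde x}$ is the $\Pi$-orbit of $w_0$. The $\Pi_0$-orbit of $w_0$ fills a proportion at least $\epsilon=[\Pi:\Pi_0]^{-1}$ of it. Hence
\[\Sigma'_n=\{[h,ag_n]: a\in\Pi_0\}\subseteq\Sigma_n\]
has at least $\epsilon q^{nd}$ elements.

By Lemma~\ref{lm:normalize}, there is an open subgroup $K_T\subseteq T(\bA_f)\cap K$ normalizing $\Pi_0$. Let $E'\supseteq E$ be given by \ref{R2}. Neither $K_T$ nor $E'$ depends on $n$. Since $[h,g_n]=[h,1]$, we have $g_nK=\gamma_nK$ for some $\gamma_n\in G(\bQ)$ fixing $h$. As $\gamma_n$ commutes with $T$, it follows that $tg_nK=g_nK$ for all $t\in K_T$. Therefore
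\[[h,tag_n]=[h,(tat^{-1})g_n]\in\Sigma'_n\qquad(t\in K_T,\ a\in\Pi_0).\]
By \ref{R2}, the set $\Sigma'_n$ is stable under $\Gal(\Qbar/E')$.\qed

\section{Algebraization and the proof of the main theorem}\label{sec:alg}

\subsection{A zero estimate}

\begin{lemma}\label{lm:zeros}
Let $F_0\in W[[u_1-1,\dots,u_d-1]]$ have nonzero reduction $\overline F_0$. If $F_0$ vanishes at $\epsilon q^{nd}$ or more points of $\mu_{q^n}^d(\bC_p)$, then $\ord\overline F_0\ge\epsilon q^n$.
\end{lemma}
\begin{proof}
Let $A$ be the coordinate ring of $\mu_{q^n}^d$ over $W$. The $W$-module $A/F_0$ has rank at least $\epsilon q^{nd}$, so $\dim_\bF A/(p,F_0)\ge\epsilon q^{nd}$.

With $v_i=u_i-1$, we have $A/p=\bF[v_1,\dots,v_d]/(v_1^{q^n},\dots,v_d^{q^n})$. Let $v^\alpha$ be the smallest monomial of $\overline F_0$ in a graded monomial order. The elements $v^\beta\overline F_0$ with $\alpha_i+\beta_i<q^n$ for all $i$ are linearly independent in $A/p$. Hence
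\[\dim_\bF A/(p,F_0)\le q^{nd}-\prod_i\max(q^n-\alpha_i,0)\le q^{n(d-1)}\sum_i\alpha_i.\]
Since $\sum\alpha_i=\ord\overline F_0$, the lemma follows.
\end{proof}

\subsection{The Tate-linear case}

\begin{theorem}\label{thm:alg}
Let $\sT\subseteq\sS_\bF^{/x}$ be a formal subtorus of dimension $d$, defined over $\bF_q$, whose Zariski closure $X$ also has dimension $d$. Then the Zariski closure $Z$ of $\bD$ in $S_{\bC_p}$ is a special subvariety of dimension $d$.
\end{theorem}
\begin{proof}
For $d=0$ this is \ref{ST2}, so let $d\ge1$. Both \S\ref{sub:leading} and Section~\ref{sec:galois} apply. We first show that $\dim Z\le d$. If not, then after renumbering, the images of $z_1,\dots,z_{d+1}$ in $B$ are algebraically independent over $\bQ$. Let $k$ be large. Below, $c_1,c_2,\dots$ are positive constants independent of $k$, $j$ and $n$.

\smallskip\noindent\textbf{Step 1: the auxiliary polynomial.}
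There are at least $\exp(c_1k^{d+2})$ polynomials in the first $d+1$ variables, of degree at most $k$, with coefficients in $\{0,\dots,2^k\}$. By Proposition~\ref{prop:leading},
\[\log[M_{k,0}:M_{k,J}]\le c_2J^{d+1}\qquad\text{for }J\ge k.\]
Take $J=\lfloor c_3k^{(d+2)/(d+1)}\rfloor$ with $c_3$ small. Two of the polynomials are then congruent modulo $M_{k,J}$. Their difference $F$ has coefficients of absolute value at most $2^k$, and by algebraic independence its image in $B$ is nonzero. Write this image as $p^jF_0$ with $\overline F_0\ne0$. Then $j\ge J\ge k$, and
\begin{equation}\label{eq:jk}
j/k\ge c_4\,j^{1/(d+2)}.
\end{equation}

\noindent\textbf{Step 2: Liouville's inequality.}
Let $y\in\Sigma'_n$ and put $\beta=F(z_1(y),\dots,z_{d+1}(y))\in\Qbar$. By \eqref{eq:ht},
\[\Ht(\beta)\le c_5k(n+1).\]
By Proposition~\ref{prop:galois}, every conjugate of $\beta$ over $E'$ is the value of $F$ at a point of $\bD$. So all these conjugates have $p$-adic absolute value at most $p^{-j}$. If $\beta\neq0$, this gives
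\[\Ht(\beta)=\Ht(\beta^{-1})\ge\frac{j\log p}{[E':\bQ]}.\]
Take $n=\lfloor c_6j/k\rfloor$ with $c_6$ small. For large $k$ the two bounds are incompatible, so $F_0$ vanishes on $\Sigma'_n$.

\smallskip\noindent\textbf{Step 3: the contradiction.}
We have $\overline F_0\in\cL_{k,j}$. Lemma~\ref{lm:zeros} and Proposition~\ref{prop:leading} give
\[\epsilon q^n\le\ord\overline F_0\le c_7j.\]
By \eqref{eq:jk}, we also have $n\ge c_4c_6\,j^{1/(d+2)}-1$. As $j\ge k$, this is impossible for large $k$.

\smallskip
Thus $\dim Z=d$, and the germ of $\bD$ at $\tilde x$ is a branch of the irreducible variety $Z$. This germ is linear in the coordinates $\log u_i$. By Corollary~\ref{cor:flat} it is linear in flat coordinates, so $Z$ is special by Lemma~\ref{lm:bialg}.
\end{proof}

\subsection{Arbitrary formal subtori}
We use the following case of Chai's rigidity theorem \cite{Ch08}. A reduced and irreducible closed formal subscheme of a formal torus over $\bF$ is a formal subtorus if it is stable under an open subgroup of $\bZ_p^\times$.

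\begin{proposition}\label{prop:closure}
Let $\sT\subseteq\sS_\bF^{/x}$ be a formal subtorus with Zariski closure $X$. After enlarging $q$, there is a formal subtorus $\sT_1$, defined over $\bF_q$, such that $\sT\subseteq\sT_1\subseteq X^{/x}$ and $\dim\sT_1=\dim X$.
\end{proposition}
\begin{proof}
The smallest closed formal subscheme containing all the formal subtori of $X^{/x}$ is reduced and stable under $\bZ_p^\times$. By rigidity, its finitely many irreducible components are subtori. So $X^{/x}$ has only finitely many maximal subtori. Choose a maximal one $\sT_1$ containing $\sT$. Since $X$ is defined over a finite field, we may enlarge $q$ so that $\sT_1$ is defined over $\bF_q$.

Let $\gamma$ be as in Corollary~\ref{cor:flat}, and let $T'\subseteq G$ be the Zariski closure of $\gamma^{\bZ}$. Enlarging $q$, we may assume that $T'$ is connected. It acts on $\mathfrak n\simeq\Lambda\otimes\bC_p$. The powers of $\gamma$ are Zariski dense in $T'$ and act by powers of $\Phi$. So this action is defined over $\bQ_p$, and it preserves the subspace spanned by the cocharacters of $\sT_1$. Its image contains the scalars, because all eigenvalues of $\Phi$ have the same absolute value $|q|\ne1$.

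Let $\Gamma\subseteq T'(\bQ)$ be the group of elements which fix $h$ and act through $\GL(\Lambda)$. As $T'$ is unirational, the closure of $\Gamma$ in $T'(\bQ_p)$ is open. The closure of its image in $\GL(\Lambda)$ therefore contains an open subgroup of $\bZ_p^\times$.

Let $\cO$ be the local ring of $\sS_\bF$ at $x$. Its henselization $\cO^h$ is the ring of elements of $\widehat\cO$ which are algebraic over $\cO$. Each $t\in\Gamma$ defines an automorphism of the formal torus $\sS_W^{/x}$. By Corollary~\ref{cor:flat} and \S\ref{sub:flat}, its germ at $\tilde x$ is a branch of a Hecke correspondence. So $t^*z_i$ is a root of a nonzero polynomial over $R$. Dividing this polynomial by a power of $p$ and reducing, we see that $t^*z_i$ modulo $p$ lies in $\cO^h$. It follows that $\Gamma$ preserves $\cO^h$.

Let $\mathfrak q\subseteq\cO^h$ be the prime ideal of functions vanishing on $\sT_1$. It lies over the generic point of $X$, so $\cO^h/\mathfrak q$ is an excellent henselian local domain of dimension $\dim X$. Its completion $\widehat\cO/\mathfrak q\widehat\cO$ is then a domain of the same dimension.

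The ideal $\mathfrak q\widehat\cO$ is stable under $\Gamma$. By continuity it is stable under an open subgroup of $\bZ_p^\times$. By rigidity it defines a formal subtorus of $X^{/x}$, which contains $\sT_1$ and has dimension $\dim X$. By maximality this subtorus is $\sT_1$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the Zariski closure of $\sT$, and let $\sT_1$ be as in Proposition~\ref{prop:closure}. By Theorem~\ref{thm:alg}, the Zariski closure $Z_1$ of the generic fiber of $\widetilde\sT_1$ is special of dimension $\dim X$. It contains $Z$.

If some of the $z_i$ are algebraically independent over $\bF$ on $\sT$, they are algebraically independent over $\bC_p$ on the generic fiber of $\widetilde\sT$, since a relation can be rescaled and reduced. Hence $\dim Z\ge\dim X$, and so $Z=Z_1$.

The reduction of $Z$ has dimension $\dim X$. It contains $\sT$, hence $X$. So $X$ is one of its irreducible components.
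\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $X^{/x}$ is a formal subtorus, its Zariski closure is the closure of $X$. Apply Theorem~\ref{thm:main}. The listed cases are Serre--Tate models by \S\ref{sub:examples}.
\end{proof}

\begin{remark}\label{rmk:limit}
Tate-linearity enters only through Proposition~\ref{prop:leading}. There it ensures that $F$ is divisible by $p^j$ on all of $\widetilde\sT$ as soon as the Witt vector $\theta(F)$ is. Suppose instead that $X^{/x}$ generates a subtorus $\sT$ of larger dimension. The estimate $\theta(F)\in\cF_k$ still holds. But divisibility of $\theta(F)$ no longer makes $F$ uniformly small at the torsion points of $\widetilde\sT$, so Step 2 fails. This is why the argument does not give Conjecture~\ref{conj:logAL}.
\end{remark}

\end{document}
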